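# Cantor sets of finite length whose polynomial hulls contain a ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge2$ we construct a Cantor set of finite length in $\mathbb C^n$ whose polynomial hull contains a ball. We also construct a compact set of finite length in $\mathbb C^2$ whose hull is nontrivial and contains no analytic disc. Sets of zero length are polynomially convex, so both results are optimal in terms of Hausdorff measure.

## 1. Introduction

Write $\widehat X$ for the polynomial hull of a compact set $X\subset\mathbb C^n$. *Length* means the Hausdorff measure $\mathcal H^1$.

Merker's theorems [Me] express the following principle. Singularities of CR functions on a minimal generic manifold $M$ first appear in codimension two, and what appears there is a complex hypersurface. Merker and Porten [MP] proved that closed sets of zero $(\dim M-2)$-dimensional measure are removable. The next question is whether analytic varieties remain the only obstruction for arbitrary sets of *finite* critical measure.

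In $\mathbb C^2$ the critical measure is length, and the obstruction is the hull. By a theorem of Stout, a compact subset of the sphere is removable exactly when it is polynomially convex (see [CS], [St]). The intrinsic form of the question is therefore a classical problem: **what can the hull of a compact set of finite length be?**

### Previous results

* Wermer [W1] and Stolzenberg [S2] proved that $\widehat X\setminus X$ is empty or a one-dimensional variety when $X$ is a real-analytic curve, respectively a finite union of smooth curves. Alexander [A1] extended this to compact subsets of continua of finite length. Dinh [D] extended it to rectifiable compact sets whose tangent cone is a line almost everywhere.
* For finite-length subsets of the sphere the same conclusion holds, but Alexander gave a finite-length set in $\mathbb C^2$ for which $\widehat X\setminus X$ is not a variety ([A2]; see also [J1], [St]).
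* Rudin [R] found a Cantor set with nontrivial hull, and asked how massive such hulls can be. Vitushkin [V] obtained a hull with interior. The best metric result is due to Jöricke [J2]: there is a Cantor set of Hausdorff *dimension* one in $\mathbb C^n$ whose hull has interior.
* Hulls without analytic discs were found by Stolzenberg [S1] and Wermer [W2]. For a Cantor set in $\mathbb C^3$ with such a hull, see [IL].

To my knowledge, three questions about sets of finite length remained open. Can the hull have interior? Must a nontrivial hull contain an analytic disc? Must a totally disconnected set of finite length be polynomially convex? We answer all three.

### New results

**Theorem 1.** *Let $n\ge2$. There is a Cantor set of finite length in $\mathbb C^n$ whose hull contains the closed unit ball.*

*More precisely, let $E\subset\mathbb C^n$ be a nonempty compact set of finite length, and let $\eta>0$. Then the $\eta$-neighbourhood of $E$ contains a Cantor set $X$ such that*
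$$\mathcal H^1(X)\le\mathcal H^1(E)+\eta,\qquad \widehat E\subset\widehat X,\qquad \operatorname{int}\widehat X\ne\emptyset .$$

**Theorem 2.** *There is a compact set $X\subset\mathbb C^2$ of finite length such that $\widehat X\neq X$ and $\widehat X$ contains no nonconstant analytic disc.*

Theorem 1 gives the sharp metric answer to Rudin's problem. Together, the two theorems show that the Wermer–Stolzenberg–Alexander description fails for general sets of finite length in both directions: the hull may have full dimension, or no analytic structure at all.

These sets cannot lie in a sphere, and we do not claim that they are nonremovable subsets of a smooth hypersurface. They show that, at finite critical measure, a proof of Merker's principle through hulls must use the ambient CR manifold.

### Method and credits

We build uncountably many holomorphic graphs over one Swiss cheese. They are separated over the centre, but only $q^l$ of them remain distinct over the boundary circles of generation $l$. Their boundaries together then have finite length, while the central fibres have positive capacity. Crossing such families produces interior points in the hull. Small copies of the resulting set can then bridge cuts in any set of finite length.

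Holomorphic functions that vanish on a boundary circle of a Swiss cheese go back to McKissick [McK]; see also [K]. The effect of crossing *thickened* complex lines was exploited by Jöricke [J1]. The square roots in Section 5 follow Wermer [W2], who built on an idea of Cole.

### Standard facts

Let $\Delta$ be the open unit disc. We use the following facts; see [St] for the first three.

**(F1)** Hulls commute with decreasing intersections of compact sets. Hence compact sets in a small enough neighbourhood of $X$ have their hulls in any prescribed neighbourhood of $\widehat X$. A polynomially convex compact set has a basis of polynomially convex compact neighbourhoods.

**(F2)** (Rossi) If a closed ball $B$ misses $X$, then $\widehat X\cap B$ lies in the hull of $\widehat X\cap\partial B$.

**(F3)** (Stolzenberg [S2]) Let $P$ be compact and polynomially convex, and let $\Gamma$ be a finite union of compact smooth curves. Then $\widehat{P\cup\Gamma}\setminus(P\cup\Gamma)$ is empty or a one-dimensional analytic subset of $\mathbb C^n\setminus(P\cup\Gamma)$.

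**(F4)** (Eilenberg; [F, 2.10.25]) A set of finite length meets almost every member of a family of parallel real hyperplanes in a finite set.

## 2. A Swiss cheese with holomorphic cut-off functions

Let $K_0=\{|z|\le4\}$. For each $l\ge1$ we shall choose a countably infinite family of open discs, the *holes of level $l$*. The closures of all holes will be pairwise disjoint and contained in $\{2<|z|<4\}$.

Let $K_l$ be $K_0$ minus the holes of level at most $l$. Let $\Lambda_l$ be the union of $\partial K_0$ and the boundaries of those holes. Put
$$\Omega_l=K_l\setminus\Lambda_l,\qquad K=\bigcap_lK_l,\qquad \Lambda=\overline{\bigcup_l\Lambda_l},\qquad \Omega=K\setminus\Lambda .$$

**Proposition 3.** *Given $0<\lambda<1$, one can choose the holes, functions $g_k:K_0\to\mathbb C$ for $k\ge1$, and a constant $A\ge1$ so that the following hold for all $k,l\ge1$.*

**(a)** *The diameters of the holes of level $l$ have sum at most $8\lambda^l$. Every neighbourhood of $\Lambda_{l-1}$ contains all but finitely many of these holes.*

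**(b)** *For each $z\in\Lambda\setminus\Lambda_{l-1}$ there is a hole $D$ of level $l$ such that $z$ is within $8\operatorname{diam}D$ of every point of $\partial D$.*

**(c)** *$|g_k|\le A^k$ and $\operatorname{Lip}(g_k)\le A^k$ on $K_0$, and $|g_k-1|\le1/4$ on $\overline\Delta$.*

**(d)** *$g_k=0$ on $\Lambda_{k-1}$.*

**(e)** *On $K_k\setminus\Lambda_{k-1}$, the function $g_k$ agrees with a zero-free meromorphic function $\tilde g_k$ on $\Omega_{k-1}$. The latter has exactly one pole in each hole of level $k$, and no other poles.*

We note some consequences. By (a), each $\Lambda_l$ is compact. Also, $\Omega_l$ arises from $\Omega_{l-1}$ by deleting a locally finite family of disjoint closed discs, so each $\Omega_l$ is open and connected.

The set $\Omega$ is open, because a small disc about one of its points meets none of the circles. It contains $\{|z|<2\}$, and $\partial\Omega\subset\Lambda$. Every $g_k$ is holomorphic and zero-free on $\Omega$.

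*Proof.* We work in the coordinate $\zeta=4/z$, in which $K_0=\{|\zeta|\ge1\}\cup\{\infty\}$.

**Step 1: the holes.** For $j\ge1$, let the $j$-th *ring* consist of the $4^j$ solutions of $c^{4^j}=e^{2^j}$. They are equally spaced on the circle $|c|=\exp(2^{-j})$. Let $\mathcal C$ be the union of the rings. For $c$ in the $j$-th ring put
$$s_c=4^{-j}/10,\qquad \rho_c=\lambda s_c^4,\qquad T_c(\zeta)=c+\rho_c\zeta .$$
The closed discs $\overline D(c,s_c)$ are pairwise disjoint, lie in $\{1<|\zeta|<2\}$, and accumulate only on the unit circle. Moreover
$$\sum_c\rho_c\le\sum_c\rho_c/s_c\le\sum_c\rho_c/s_c^2=\lambda/300. \tag{1}$$

For a word $\alpha=(c_1,\dots,c_l)$ put $T_\alpha=T_{c_1}\circ\dots\circ T_{c_l}$, and let
$$D_\alpha=T_\alpha(\Delta),\qquad D_\alpha^*=T_\alpha(2\overline\Delta).$$
The discs $D_\alpha$ with $|\alpha|=l$ are the holes of level $l$. Their radii have sum at most $\lambda^l$. The discs $D^*_{\alpha c}$, $c\in\mathcal C$, are disjoint, lie in $D_\alpha^*\setminus\overline{D_\alpha}$, and accumulate only on $\partial D_\alpha$.

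It follows that every neighbourhood of $\Lambda_{l-1}$ contains all but finitely many $D_\alpha^*$ with $|\alpha|=l$. Hence $\Lambda_{l-1}\cup\bigcup_{|\alpha|=l}D_\alpha^*$ is compact and contains $\Lambda$. On $\{1\le|\zeta|\le2\}$, the map $\zeta\mapsto4/\zeta$ multiplies distances by factors between $1$ and $4$. This proves (a) and (b).

**Step 2: the first function.** The product
$$\psi(\zeta)=\prod_{j\ge1}\bigl(1-e^{2^j}\zeta^{-4^j}\bigr)^{-1}$$
is meromorphic and zero-free on $\{|\zeta|>1\}\cup\{\infty\}$, with poles exactly at $\mathcal C$. We claim that
$$|\psi(\zeta)|\le\frac{C}{\operatorname{dist}(\zeta,\mathcal C)}\exp\Bigl(-\frac1{6(|\zeta|-1)}\Bigr),\qquad 1<|\zeta|\le2. \tag{2}$$

Choose $j\ge1$ with $\frac34 2^{-j}\le\log|\zeta|\le\frac32 2^{-j}$. The modulus of $e^{2^i}\zeta^{-4^i}$ is at least $\exp(2^{i-2})$ for $i<j$, and at most $\exp(-2^{i-1})$ for $i>j$. So the factors with $i\ne j$ have product of modulus at most $C\exp(-2^{j-2})$.

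The $j$-th factor has modulus at most $C/\operatorname{dist}(\zeta,\mathcal C)$, by the elementary bound
$$|1-e^v|\ge C^{-1}\min\{1,\operatorname{dist}(v,2\pi i\mathbb Z)\}.$$
Since $2^{j-2}\ge 1/(6(|\zeta|-1))$, this proves (2).

Fix a smooth function $\chi$ equal to $0$ on $\{|\zeta|\le1/4\}$ and to $1$ on $\{|\zeta|\ge1/2\}$. Define $\Psi=0$ on $\overline\Delta$, $\Psi=(\chi\circ T_c^{-1})\psi$ on each $D(c,\rho_c)$, and $\Psi=\psi$ elsewhere.

The radius $\rho_c$ is comparable to $(|c|-1)^8$. Thus, near the unit circle, $\operatorname{dist}(\zeta,\mathcal C)\ge C^{-1}(|\zeta|-1)^8$ on the support of $\Psi$. By (2) and Cauchy's estimates,
$$|\Psi|+|\nabla\Psi|=O\bigl((|\zeta|-1)^p\bigr)\quad\text{as }|\zeta|\downarrow1,\ \text{for every }p.$$
Hence there is $B\ge1$ such that
$$|\Psi|+|\nabla\Psi|\le B\ \text{ on }\mathbb C,\qquad |\Psi|\le B\rho_c\ \text{ on }D(c,s_c). \tag{3}$$
For $|\zeta|\ge4$ we have $\sum_j e^{2^j}|\zeta|^{-4^j}\le0.12/|\zeta|$, so
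$$|\Psi(\zeta)-1|\le\frac1{4|\zeta|}\qquad(|\zeta|\ge4). \tag{4}$$

**Step 3: iteration.** Put $h_0=1$. Define $h_{k+1}=0$ on $\overline\Delta$, and
$$h_{k+1}=\Psi H_k,\qquad H_k=\prod_{c\in\mathcal C}h_k\circ T_c^{-1}\qquad\text{on }\{|\zeta|>1\}.$$
Let $A_0=5B$. We show by induction that:

* $|h_k|\le A_0^k$ and $\operatorname{Lip}(h_k)\le A_0^k$ on $\mathbb C$;
* $h_k$ is holomorphic on $\{|\zeta|>2\}$, and $|h_k-1|\le1/|\zeta|$ for $|\zeta|\ge4$.

Assume this for $k$. Cauchy's estimate gives $|h_k'|\le4/|\zeta|^2$ for $|\zeta|\ge8$. So outside $D(c,s_c)$ the factor $u_c=h_k\circ T_c^{-1}$ is holomorphic and satisfies
$$|u_c-1|\le\frac{\rho_c}{|\zeta-c|}\le\frac{\rho_c}{s_c},\qquad |u_c'|\le\frac{4\rho_c}{s_c^2}.$$
By (1), $H_k$ converges and is locally Lipschitz on $\{|\zeta|>1\}$.

A point lies in at most one disc $D(c,s_c)$. At that point, the product of all the other factors has modulus at most $2$ and derivative at most $1$. Therefore $|H_k|\le2A_0^k$. Almost everywhere, $|\nabla H_k|\le A_0^k(1+2/\rho_c)$ on $D(c,s_c)$, and $|\nabla H_k|\le1$ off these discs.

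By (3), both $|h_{k+1}|$ and $|\nabla h_{k+1}|$ are at most $5BA_0^k$. The function $h_{k+1}$ is continuous across the unit circle, so the first assertion follows. For $|\zeta|\ge4$, (1) gives $|H_k-1|\le1/(75|\zeta|)$. Together with (4), this gives the second assertion.

Since $\Lambda_k=\Lambda_0\cup\bigcup_cT_c(\Lambda_{k-1})$, induction shows that $h_k=0$ on $\Lambda_{k-1}$.

Next define $\tilde h_1=\psi$ on $\Omega_0$, and $\tilde h_{k+1}=\psi\prod_c\tilde h_k\circ T_c^{-1}$ on $\Omega_k$. Each $T_c^{-1}$ maps $\Omega_k$ into $\Omega_{k-1}$, and $K_{k+1}\setminus\Lambda_k$ into $K_k\setminus\Lambda_{k-1}$. The products converge by the same estimates. By induction, $\tilde h_k$ is meromorphic and zero-free, has its poles exactly at the centres of the discs $D_\alpha$ with $|\alpha|=k$, and equals $h_k$ on $K_k\setminus\Lambda_{k-1}$.

Finally put $g_k(z)=h_k(4/z)$ and $g_k(0)=1$. Then (d) and (e) hold. Property (c) holds for a suitable $A\ge A_0$, by the chain rule on $\{|z|\ge1/2\}$ and Cauchy's estimate on $\{|z|\le1/2\}$. ∎

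The next lemma supplies the length estimate for both constructions.

**Lemma 4.** *Let $X\subset\Lambda\times\mathbb C^m$ have fibres $X_z$. Suppose that, for all $z,z'\in\Lambda$, every point of $X_z$ is within $L|z-z'|$ of $X_{z'}$. Suppose also that $\#X_z\le q^l$ for $z\in\Lambda_l$, where $q\lambda<1$. Then $\mathcal H^1(X)<\infty$.*

*Proof.* If $z_0\in\Lambda_l$, the part of $X$ over $\overline D(z_0,r)$ is covered by $q^l$ sets of diameter at most $2(1+L)r$. Thus the part of $X$ over the boundary of a hole $D$ of level $l$ has length at most $Cq^l\operatorname{diam}D$. The outer circle is treated in the same way. By (a), the part over $\bigcup_l\Lambda_l$ has length at most $C\sum_l(q\lambda)^l<\infty$.

By (a) and (b), for every $l$ the remaining part of $X$ is covered by sets whose diameters have sum at most $C(q\lambda)^l$. It therefore has length zero. ∎

## 3. A set of finite length whose hull contains a ball

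**Proposition 5.** *For $n\ge2$ there is a compact set $Z\subset\mathbb C^n$ of finite length such that:*

1. *$\widehat Z$ contains the closed unit ball;*
2. *if $X$ is compact of finite length and $\rho>0$, then $X\cap(v+\rho Z)=\emptyset$ for almost every $v\in\mathbb C^n$.*

*Proof.* Apply Proposition 3 with $\lambda=2^{-n}$, and put $\varepsilon=(4A)^{-n}$. For $0<\delta\le1/(2n)$ set
$$r=\delta\varepsilon^3/2,\qquad R=1/4,\qquad \sigma=r^{1-1/n}R^{1/n}.$$
Since $\sigma/\delta\to\infty$ as $\delta\to0$, we can fix $\delta$ so that $2\delta\le\sigma$. Note that $r<\sigma<R$.

**Step 1: the set.** Let $\Sigma=\{-1,1\}^{\mathbb N}$, with the product topology. For $a\in\Sigma$ and $1\le j\le n$ define
$$\varphi_a^j(z)=\delta\sum_{k\ge1}a_k\varepsilon^k\prod_{i\ne j}g_k(z_i),\qquad z\in K_0^n .$$
This is continuous in $(a,z)$. By (c), $|\varphi_a^j|\le\delta$, and $\varphi_a^j$ has Lipschitz constant at most $n\delta\le1/2$ for the maximum norm.

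Fix an index $i$, sequences $\mathbf a=(a^j)_{j\ne i}\in\Sigma^{n-1}$, and $t\in K$. By the contraction principle, the system
$$z_i=t,\qquad z_j=\varphi^j_{a^j}(z),\quad |z_j|\le1\quad(j\ne i)$$
has a unique solution $z=\gamma_{i,\mathbf a}(t)$. It is continuous in $(\mathbf a,t)$ and $1$-Lipschitz in $t$ for the maximum norm. It is holomorphic for $t\in\Omega$, being the uniform limit of holomorphic iterates. Define the compact sets
$$Z_i=\{\gamma_{i,\mathbf a}(t):\mathbf a\in\Sigma^{n-1},\ t\in\Lambda\},\qquad Z=Z_1\cup\dots\cup Z_n .$$

If $t\in\Lambda_l$, every term with $k>l$ in the system contains the factor $g_k(t)=0$. So $\gamma_{i,\mathbf a}(t)$ depends only on the first $l$ signs of each $a^j$. Lemma 4, with $q=2^{n-1}$, shows that $Z$ has finite length.

By the maximum principle on $\Omega$, we have $\gamma_{i,\mathbf a}(K)\subset\widehat Z$. In particular:

$(*)$ Let $z\in\overline\Delta^n$. If, for all indices $j$ except at most one, $z_j=\varphi^j_{a^j}(z)$ for some $a^j\in\Sigma$, then $z\in\widehat Z$.

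**Step 2: a capacity estimate.** Suppose that $a,b\in\Sigma$ first differ at place $k$. Since $|g_m-1|\le1/4$ on $\overline\Delta$ and $\varepsilon\le4^{-n}$, on $\overline\Delta^n$ we have
$$|\varphi_a^j-\varphi_b^j|\ge2\delta\varepsilon^k\Bigl[(3/4)^{n-1}-(5/4)^{n-1}\frac{\varepsilon}{1-\varepsilon}\Bigr]\ge2\delta\varepsilon^{k+1}. \tag{5}$$

Fix $N\ge1$ and put $d=2^N$. Let $\Sigma_N$ be the set of the $d$ sequences with $a_k=1$ for all $k>N$. Define holomorphic functions on $\Delta^n$ by
$$P_j(z)=\prod_{a\in\Sigma_N}\bigl(z_j-\varphi_a^j(z)\bigr).$$

Given $z$, choose $a\in\Sigma_N$ minimizing $|z_j-\varphi_a^j(z)|$. There are $2^{N-k}$ sequences $b\in\Sigma_N$ that first differ from $a$ at place $k$. For each of them, (5) gives $|z_j-\varphi_b^j(z)|\ge\delta\varepsilon^{k+1}$. Since $\sum_k2^{N-k}\le d$ and $\sum_k(k+1)2^{N-k}\le3d$, we obtain
$$|P_j(z)|\ge(2r)^d\min_{a\in\Sigma_N}|z_j-\varphi_a^j(z)|. \tag{6}$$

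**Step 3: the hull contains $\delta\overline\Delta^n$.** Let
$$U=\{z\in\Delta^n:|P_j(z)|<2^{-d}\text{ for all }j\}.$$
On $U$ we have $|z_j|<\frac12+\delta\le\frac34$. Hence $P=(P_1,\dots,P_n)$ is a proper holomorphic map from $U$ to the polydisc $2^{-d}\Delta^n$.

Fix $z^0\in\delta\overline\Delta^n$ and a polynomial $f$. Then $|P_j(z^0)|\le(2\delta)^d\le\sigma^d$, so $z^0\in U$.

The map $P$ is a finite branched covering. Therefore
$$v(w)=\max\{|f(z)|:z\in U,\ P(z)=w\}$$
is continuous and plurisubharmonic on $2^{-d}\Delta^n$. Consequently
$$m(t_1,\dots,t_n)=\max\{v(w):|w_j|\le e^{t_j}\text{ for all }j\}$$
is a convex function of $t$.

Let $t^{(i)}$ have $i$-th coordinate $d\log R$ and all other coordinates $d\log r$. The average of $t^{(1)},\dots,t^{(n)}$ is $(d\log\sigma,\dots,d\log\sigma)$. Thus $|f(z^0)|\le m(t^{(i)})$ for some $i$. In other words, there are an index $i_N$ and a point $z^N\in U$ with
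$$|f(z^0)|\le|f(z^N)|,\qquad |P_j(z^N)|\le r^d\quad(j\ne i_N).$$
By (6), for each $j\ne i_N$ there is $a^{j,N}\in\Sigma$ with
$$|z_j^N-\varphi^j_{a^{j,N}}(z^N)|\le2^{-d}.$$

Let $N\to\infty$ along a subsequence on which $i_N$ is constant and $z^N$ and all the $a^{j,N}$ converge. By $(*)$, the limit $z^\infty$ lies in $\widehat Z$. Hence
$$|f(z^0)|\le|f(z^\infty)|\le\max_Z|f|.$$
Since $f$ was arbitrary, $z^0\in\widehat Z$.

**Step 4: general position.** Put $s=4^{-nN}$. Changing the signs after place $N$ changes each $\varphi_a^j$ by at most $\delta s$. It therefore changes $\gamma_{i,\mathbf a}$ by at most $s$ in the maximum norm.

So $Z$ lies within distance $Cs$ of $n2^{(n-1)N}\le ns^{-1/2}$ uniformly Lipschitz images of $K$. It is thus covered by $Cs^{-5/2}$ balls of radius $Cs$. It follows that, for all $0<s\le1$, the $s$-neighbourhood of $Z$ has volume at most $Cs^{2n-5/2}\le Cs^{3/2}$.

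Let $X$ have finite length, and let $0<\tau\le1$. Cover $X$ by balls of radii $s_m\le\tau$ with $\sum s_m\le\mathcal H^1(X)+1$. The difference set $X-Z$ then has volume at most
$$C\sum_ms_m^{3/2}\le C\tau^{1/2}\bigl(\mathcal H^1(X)+1\bigr).$$
So $X-Z$ is Lebesgue null. By scaling, so is $X-\rho Z$. This is assertion 2. Replacing $Z$ by $\delta^{-1}Z$ gives assertion 1. ∎

## 4. Proof of Theorem 1

**Lemma 6.** *Let $X$ be compact of finite length, let $O\supset X$ be open, and let $\eta>0$. There is a compact set $X'\subset O$ such that $X\subset\widehat{X'}$, $\mathcal H^1(X')\le\mathcal H^1(X)+\eta$, and $X'$ is a finite union of disjoint compact sets of diameter less than $\eta$.*

*Proof.* By (F4), choose a finite grid of real hyperplanes that cuts a box containing $X$ into boxes of diameter less than $\eta$, and that meets $X$ in only finitely many points $p_1,\dots,p_s$.

For $\rho>0$, the compact set $X^\rho=X\setminus\bigcup_iB(p_i,\rho)$ misses the grid. It therefore splits into finitely many disjoint compact sets of diameter less than $\eta$.

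By Proposition 5, there are vectors $v_i$ with $|v_i|<\rho$ such that $Z^{(i)}=p_i+v_i+2\rho Z$ misses $X$. The hull of $Z^{(i)}$ contains $B(p_i,\rho)$. Hence the hull of
$$X'=X^\rho\cup Z^{(1)}\cup\dots\cup Z^{(s)}$$
contains $X$. For small $\rho$, the sets $Z^{(i)}$ are pairwise disjoint, lie in $O$, have diameter less than $\eta$, and have total length $2s\rho\,\mathcal H^1(Z)<\eta$. ∎

*Proof of Theorem 1.* Let $O$ be the open $\eta$-neighbourhood of $E$. Add a small copy of $Z$ to $E$ to obtain a compact set $X_0\subset O$ with
$$\mathcal H^1(X_0)\le\mathcal H^1(E)+\eta/2,\qquad\operatorname{int}\widehat{X_0}\ne\emptyset.$$
Choose a compact neighbourhood $Q_0\subset O$ of $X_0$, and put $\eta_k=2^{-k-1}\eta$.

For $k\ge1$, obtain $X_k$ by applying Lemma 6 to $X_{k-1}$, $\operatorname{int}Q_{k-1}$ and $\eta_k$. Then choose a compact neighbourhood $Q_k\subset Q_{k-1}$ of $X_k$ so small that:

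* $Q_k$ is a finite union of disjoint compact sets of diameter less than $\eta_k$;
* $Q_k$ is covered by open sets of diameter less than $\eta_k$, whose diameters have sum at most $\mathcal H^1(X_k)+\eta_k$.

The set $Q=\bigcap_kQ_k$ is compact and totally disconnected, and $\mathcal H^1(Q)\le\mathcal H^1(E)+\eta$. Each $\widehat{Q_k}$ contains $\widehat{X_0}$, so $\widehat Q\supset\widehat{X_0}$ by (F1).

It remains to deal with the isolated points $x_1,x_2,\dots$ of $Q$. For each $m$, add to $Q$ a Cantor set of zero length that contains $x_m$, lies in $O$, and lies within distance
$$\min\{1/m,\ \tfrac13\operatorname{dist}(x_m,Q\setminus\{x_m\})\}$$
of $x_m$. The resulting set $X$ is compact and has no isolated points. Each added piece is open and closed in $X$, so $X$ is totally disconnected. Thus $X$ is a Cantor set with the required properties.

The first assertion of the theorem is the case $E=Z$. ∎

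## 5. Proof of Theorem 2

Apply Proposition 3 with $\lambda=1/4$. For each $k\ge1$, fix a point $e_k$ in some hole of level $k$, different from the pole of $\tilde g_k$ in that hole.

Given points $b_k\in\Omega$ and numbers $\varepsilon_k>0$, define the two-valued functions
$$F_k(z)=\frac1{z-e_k}\pm g_k(z)\sqrt{z-b_k},\qquad z\in K_k .$$
Taking all choices of signs, put
$$W_N(z)=\sum_{k\le N}\varepsilon_kF_k(z),\qquad Y_N=\{(z,w):z\in K_N,\ w\in W_N(z)\}.$$
Each $Y_N$ is compact. The poles $e_k$ serve to keep sheets of earlier generations out of the hull.

**Lemma 7.** *For every $N\ge1$, the set $Y_N$ is polynomially convex.*

*Proof.* Fix $N$, and let $\varphi(z)=\sum_{k\le N}\varepsilon_k/(z-e_k)$. For $0\le l\le N$, let $\Gamma_l$ be the part of $Y_N$ over $\Lambda_l$. Put $\Gamma_{-1}=\emptyset$ and $\Omega_{-1}=\mathbb C$, and call $\{|z|>4\}$ the hole of level $0$.

We show by induction on $l$ that $\Gamma_l$ is polynomially convex for $l<N$, and that $\widehat{\Gamma_N}=Y_N$. So let $0\le l\le N$, and assume that $\Gamma_{l-1}$ is polynomially convex.

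Let $\Omega'$ be $\Omega_{l-1}$ minus the poles of $\varphi$ and, if $l\ge1$, those of $\tilde g_l$. Define $S\subset\Omega'\times\mathbb C$ by
$$w=\varphi(z)+\sum_{k\le l}\pm\,\varepsilon_k\tilde g_k(z)\sqrt{z-b_k}.$$
Taking the product over all choices of signs shows that $S=\{p=0\}$, where $p(z,w)$ is a monic polynomial in $w$ with coefficients holomorphic on $\Omega'$.

By (d) and (e), $\Gamma_l\setminus\Gamma_{l-1}$ is exactly the part of $S$ over the boundaries of the holes of level $l$. Over each such circle it is a finite union of smooth curves, because no $b_k$ lies on the circle.

**Step 1: $\widehat{\Gamma_l}\setminus\Gamma_l$ is empty or a purely one-dimensional analytic subset of $\mathbb C^2\setminus\Gamma_l$.**

Given $x\notin\Gamma_l$, choose a polynomially convex compact neighbourhood $P$ of $\Gamma_{l-1}$ that omits $x$. By (a), all but finitely many of the curves just described lie in $P$. By (F3), near $x$ the set $\widehat{\Gamma_l}$ is contained in an analytic curve.

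By (F2), it has the local maximum property there. It therefore has no isolated points. It also has no relative boundary points in the regular part of the curve. Indeed, near such a point a function $1/(u-a)$ of a local coordinate $u$ would have a strict local maximum in modulus. So it is locally a union of irreducible components of the curve.

Let $V$ be an irreducible component of $\widehat{\Gamma_l}\setminus\Gamma_l$. It is bounded, and $\overline V\setminus V\subset\Gamma_l$.

**Step 2: a nonempty open subset of $V$ lies in $S$.**

Since $\Gamma_{l-1}$ is polynomially convex, there is a polynomial $f$, nonconstant on $V$, such that $|f|<M:=\max_{\overline V}|f|$ on $\Gamma_{l-1}$. By the maximum principle,
$$\overline V\cap\{|f|=M\}\subset\Gamma_l\setminus\Gamma_{l-1}.$$
For $M'<M$ close to $M$, the compact set $\overline V\cap\{|f|\ge M'\}$ therefore lies in $\Omega'\times\mathbb C$.

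Apply the maximum principle to $f^mp$ on $V\cap\{|f|>M'\}$. At every boundary point, either $|f|=M'$ or $p=0$. Hence $|p|\le C(M'/|f|)^m$ on this set. Letting $m\to\infty$ gives $p=0$ there.

**Step 3: conclusion.**

By Step 2, $V$ contains an open piece of an irreducible component $S'$ of $S\cap(U\times\mathbb C)$. Here $U$ is either $\Omega_l\cap\Omega'$, or the intersection of a hole of level $l$ with $\Omega'$.

Since $U\times\mathbb C$ misses $\Gamma_l$, the identity theorem gives $S'\subset V$. So $S'$ is bounded. Since $U$ is connected and $p$ is monic, $S'$ projects onto $U$.

The set $U$ cannot come from a hole. For $l=0$ the hole is unbounded. For $l\ge1$, all roots of $p$ tend to infinity at the pole of $\tilde g_l$ in the hole. Thus $U=\Omega_l\cap\Omega'$.

If $l<N$, all roots of $p$ tend to infinity at $e_N\in\Omega_l$, which is again impossible. So no component $V$ exists, and $\Gamma_l$ is polynomially convex.

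If $l=N$, then $S'\subset Y_N\setminus\Gamma_N$. The latter is a closed analytic subset of $\mathbb C^2\setminus\Gamma_N$, so it contains $V$. Hence $\widehat{\Gamma_N}\subset Y_N$. The reverse inclusion is the maximum principle on $Y_N\setminus\Gamma_N$. ∎

*Proof of Theorem 2.* Let $B_1,B_2,\dots$ be discs forming a basis for the topology of $\Omega$, and put $W_0=\{0\}$. For $N=1,2,\dots$ we choose $b_N$, then $\varepsilon_N$, then $\tau_N>0$, so that:

1. $\varepsilon_N|F_N|\le2^{m-N}\tau_m$ on $K_N$, for $1\le m<N$;
2. $\varepsilon_NF_N$ is $2^{-N}$-Lipschitz on $\Lambda$ for the Hausdorff distance;
3. $\tau_N\le4^{-N}$, and every compact set in the closed $\tau_N$-neighbourhood of $Y_N$ has its hull in the $1/N$-neighbourhood of $Y_N$;
4. no continuous function $w$ on $B_N$ satisfies $\operatorname{dist}(w(z),W_N(z))\le\tau_N$ throughout $B_N$.

**Making the choices.** Take a closed disc $B\subset B_N$ on which $W_{N-1}$ consists of finitely many holomorphic functions with pairwise disjoint graphs. Such a disc exists: avoid the earlier branch points, discard identical branches, and avoid the discrete set where distinct branches meet. Let $b_N$ be the centre of $B$.

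Since $b_N\notin\Lambda$, the two-valued function $F_N$ is Lipschitz on $\Lambda$. So conditions 1 and 2 hold for small $\varepsilon_N$.

The function $g_N$ has no zeros on $B$. Hence, for small $\varepsilon_N$, the graph of $W_N$ over $\partial B$ is a disjoint union of connected double covers of $\partial B$. It has no continuous section.

Take $\tau_N$ smaller than one third of the least distance between distinct points of $W_N(z)$, for $z\in\partial B$. A function as in condition 4 would give a continuous section, by passing to the nearest point of $W_N(z)$. So condition 4 holds. Condition 3 holds for small $\tau_N$, by Lemma 7 and (F1).

**The set $X$.** For $z\in K$, let $W(z)=\sum_{k\ge1}\varepsilon_kF_k(z)$, again with all choices of signs. By condition 1, $W(z)$ is a compact set within Hausdorff distance $\tau_N$ of $W_N(z)$. So the sets
$$Y=\{(z,w):z\in K,\ w\in W(z)\},\qquad X=Y\cap(\Lambda\times\mathbb C)$$
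are compact. They are different, since $\Omega\neq\emptyset$.

For $z\in\Lambda_l$, property (d) gives $\#W(z)\le2^l$. By condition 2 and Lemma 4, $X$ has finite length. In particular, its projection $\Lambda$ has no interior.

**Its hull is $Y$.** By the maximum principle, the part of $Y_N$ over $K$ lies in the hull of its part over $\Lambda$. Letting $N\to\infty$ gives $Y\subset\widehat X$.

Conversely, let $(z,w)\in\widehat X$. By condition 3, it is the limit of points $(z_N,w_N)\in Y_N$. Hence $z\in K$. For $N>m$, condition 1 gives $\operatorname{dist}(w_N,W_m(z_N))\le\tau_m$. Therefore $\operatorname{dist}(w,W(z))\le2\tau_m$ for every $m$, and $(z,w)\in Y$.

**There are no discs.** Suppose that $(z,w):\Delta\to Y$ is holomorphic. Each fibre of $W$ is covered by $2^N$ discs of radius $4^{-N}$, for every $N$, and so has no interior. If $z$ is constant, it follows that $w$ is constant.

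If $z$ is nonconstant, its image is open and therefore meets $\Omega$. Inverting $z$ near a regular point gives a holomorphic selection of $W$ over some $B_N$. This contradicts condition 4. ∎

## 6. Sharpness and consequences

**Sharpness.** Neither theorem holds for sets of zero length, or even for purely unrectifiable sets of finite length. We recall the short argument.

For such a compact set $X$, the Besicovitch–Federer projection theorem [F, §3.3] shows that $\operatorname{Re}L(X)$ and $\operatorname{Im}L(X)$ are null for almost every complex linear form $L$. Then $L(X)$ is totally disconnected. By Runge's theorem, $\overline L$ is a uniform limit of polynomials on $X$. Taking $n$ independent such forms and applying the Stone–Weierstrass theorem shows that polynomials are dense in $C(X)$. Hence $\widehat X=X$.

**Every compact set can be captured.** *If $F\subset\mathbb C^n$, $n\ge2$, is compact and nonempty, then every neighbourhood of $F$ contains a Cantor set $X$ of finite length with $F\subset\operatorname{int}\widehat X$.* To see this, cover $F$ by finitely many small open balls. Each lies in the hull of a small copy of $Z$. Apply Theorem 1 to the union of these copies.

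**A nonremovable singularity for pseudoconvexity.** Let $X\subset\mathbb C^2$ be as in Theorem 1. By Słodkowski's theorem [Sl], $B\setminus\widehat X$ is pseudoconvex for every open ball $B$ that misses $X$. Thus the domain $\mathbb C^2\setminus\widehat X$ is locally pseudoconvex at every boundary point outside a Cantor set of finite length. Yet its complement contains a ball, and by Hartogs' theorem all its holomorphic functions extend to $\mathbb C^2$.
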